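\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\poly}{Poly}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem*{mthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\title{Topological rigidity of small copies of the cubic connectedness locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cubic connectedness locus contains infinitely many primitive small copies of itself, each in bijection with the whole locus by straightening. Inou proved that these bijections are discontinuous.

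We show that the obstruction lies in the spaces themselves: the closures of the hyperbolic parts of two copies are homeomorphic only if the copies differ by one of the four symmetries of the cubic family. In particular, if hyperbolicity is dense among cubic polynomials, then no proper primitive copy is homeomorphic to the cubic connectedness locus.
\end{abstract}

\maketitle

\section{Introduction}

Let $\poly(3)=\{z^3+az+b\}$, and let $\cC(3)$ be the set of its elements with connected Julia set. Douady and Hubbard \cite{DH} showed that the small copies of the Mandelbrot set are homeomorphic to the whole set. The locus $\cC(3)$ also has small copies. Take $f_0(z)=z^3+c$ whose critical point has period $N$, and assume that $f_0$ is \emph{primitive}, i.e., its bounded Fatou components have disjoint closures. Write $\lambda_f$ for the rational lamination of $f$, put $\lambda=\lambda_{f_0}$, and set
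\[
 \cR(\lambda)=\{f\in\cC(3);\ \lambda_f\supset\lambda\}.
\]
For every $f\in\cR(\lambda)$, the iterate $f^N$ has a cubic-like restriction. Straightening it gives a map $\chi_\lambda:\cR(\lambda)\to\cC(3)$, which is injective by Inou and Kiwi \cite{IK} and surjective by Shen and Wang \cite{SW}. We call $\cR(\lambda)$ a \emph{copy of period $N$}. The copy of period one is $\cC(3)$ itself.

Inou \cite{I2} proved that $\chi_\lambda$ is discontinuous when $N>1$. This excludes one particular map, and does not decide whether $\cC(3)$ is topologically self-similar. The distinction matters, since pieces of the Mandelbrot set admit many homeomorphisms other than straightening \cite{BF}.

Here we consider arbitrary homeomorphisms. For a copy $X$, let $X^h$ be the closure of the set of hyperbolic polynomials in $X$. By a \emph{symmetry} we mean an element of the group of order four generated by $(a,b)\mapsto(a,-b)$ and $(a,b)\mapsto(\bar a,\bar b)$.

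\begin{mthm}
For two copies $X$ and $\wt X$, the following are equivalent:
\begin{enumerate}
\item $X^h$ and $\wt X^h$ are homeomorphic;
\item some homeomorphism $X\to\wt X$ maps the set of hyperbolic polynomials in $X$ onto that in $\wt X$;
\item $\wt X$ is the image of $X$ under a symmetry.
\end{enumerate}
\end{mthm}

No compatibility with periods, laminations or any other dynamical data is assumed in (1).

\begin{cor}\label{cor-main}
If $X$ is a copy of period $N>1$, then $X^h$ is not homeomorphic to $\cC(3)^h$. If every interior component of $\cC(3)$ is hyperbolic, then two copies are homeomorphic only when they are symmetric, and no copy of period $N>1$ is homeomorphic to $\cC(3)$.
\end{cor}

The hypothesis in the second sentence is Fatou's conjecture for cubic polynomials. It serves only to prevent a homeomorphism from exchanging hyperbolic and non-hyperbolic components, and we have not been able to remove it. The Main Theorem does not depend on it.

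The closest earlier results concern maps which are given by the dynamics. Inou's proof \cite{I2} shows that a continuous straightening would preserve the moduli of certain repelling multipliers. Epstein, in unpublished work described in \cite{I2}, used \'Ecalle--Voronin invariants to prove discontinuity on the boundary of the main hyperbolic component. Inou and Mukherjee \cite{IM1,IM2} proved discontinuity for Tricorn-like sets.

We follow these authors in extracting an analytic conjugacy from parabolic implosion, and then making it global by \cite{I1}. The recovery of a map from its parabolic invariants is studied in \cite{LM,IM2,CL}, and Section~\ref{sec-conj} is an argument of that kind. The new difficulty is that an arbitrary homeomorphism of parameter spaces comes with no conjugacy between dynamical planes. All analytic information has to be read from the topology.

\begin{question}
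Does the Main Theorem hold in degree $d\ge4$? Can the hypothesis in Corollary~\ref{cor-main} be removed without proving Fatou's conjecture?
\end{question}

The proof has three steps. Let $H:X^h\to\wt X^h$ be a homeomorphism.

First, $H$ preserves the hyperbolic components with two attracting cycles, and on their distinguished boundaries it preserves both multipliers up to complex conjugation (Theorem~\ref{thm-mult}). The denominator of a rotation number is detected by counting the components which meet at a point.

Secondly, we let two attracting cycles collide. The distinguished boundaries of infinitely many components then accumulate on a parabolic curve, and Morera's theorem forces $H$ to be holomorphic on an open piece of it. It follows that $H$ preserves a horn map (Theorem~\ref{thm-horn}).

Thirdly, this horn map determines the polynomial (Theorem~\ref{thm-conj}).

\section{Small copies}

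This section collects the properties of copies which we need. Let $X=\cR(\lambda)$ be a copy of period $N$. The following facts are proved in \cite{IK}, except for the surjectivity in (b), which is the main theorem of \cite{SW}.
\begin{itemize}
\item[(a)] $X$ is compact. Each $f\in X$ has a cubic-like restriction $F=f^N:U'\to U$ whose filled Julia set $K(F)$ is connected and contains both critical points of $f$.
\item[(b)] Every element of $\cC(3)$ is hybrid equivalent to such an $F$.
\item[(c)] $\lambda_f$ is the combinatorial tuning of $\lambda$ by the lamination of $\chi_\lambda(f)$. In particular, $\lambda_f=\lambda$ if $\partial K(F)$ is a Jordan curve.
\item[(d)] Different hyperbolic components in $\cC(3)$ have different rational laminations.
\end{itemize}
The lamination is constant on a hyperbolic component. So the hyperbolic part of $X$ is a union of hyperbolic components of $\poly(3)$, which we call the \emph{components of $X$}. Their union is the interior of $X^h$, because a stable component containing a hyperbolic map is hyperbolic. By invariance of domain, a homeomorphism $X^h\to\wt X^h$ maps the components of $X$ onto those of $\wt X$.

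For $g$ close to $f\in X$, let $F_g$ be the cubic-like restriction of $g^N$ close to $F$.

\begin{lem}\label{lem-local}
Let $f\in X$. The sets $f^j(K(F))$, $0\le j<N$, are pairwise disjoint. If $g$ is close to $f$ and $K(F_g)$ is connected, then $g\in X$.
\end{lem}

\begin{proof}
We may assume $N>1$. Since $f_0$ is primitive, it has a Yoccoz puzzle whose vertices avoid the closures of the bounded Fatou components, and in which every nest of pieces shrinks to a point or to the closure of a Fatou component; see \cite[\S3]{SW}. The same angles define a puzzle for $f$ with the same combinatorics, whose critical nest shrinks to $K(F)$. Fix a depth at which the $N$ points of the critical cycle of $f_0$ lie in pieces with disjoint closures. This gives the first assertion.

The vertices for $f$ avoid the orbit of $K(F)$, so they are eventually repelling and not precritical. Hence the puzzle persists up to the chosen depth for $g$ near $f$. Moreover, $K(F_g)$ lies in a small neighborhood of $K(F)$. If it is connected, both critical orbits of $g$ therefore visit the pieces of this depth as the critical orbit of $f_0$ does. Pulling back, we see by induction that this holds at every depth, and that $g$ has the same puzzle as $f_0$.

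Thus $\lambda_g$ contains all the pairs of angles which bound puzzle pieces. Because of the way the nests of $f_0$ shrink, these pairs and their rational limits generate $\lambda$. Since $\lambda_g$ is closed in $(\Q/\Z)^2$ \cite{Ki}, we get $\lambda_g\supset\lambda$.
\end{proof}

In particular, $g\in X$ whenever $F_g$ has two attracting cycles.

\section{Boundaries of hyperbolic components}

In this section we describe how hyperbolic components touch each other. We use three known results.
\begin{itemize}
\item[(FS)] Count a parabolic cycle as many times as it has cycles of petals. Then a cubic polynomial has at most two non-repelling cycles, and if it has two, it lies in $\cC(3)$ \cite{Sh1}. Since $\cC(3)$ is compact, only finitely many cubic polynomials have two cycles of petals of given periods.
\item[(T1)] The multipliers of distinct non-repelling cycles have independent differentials on $\poly(3)$, provided that they differ from $1$ and that a superattracting cycle contains only one, simple, critical point. If a cycle with multiplier $1$ and one petal splits into cycles with multipliers $\rho_1,\rho_2$, then $(1-\rho_1)^2+(1-\rho_2)^2$ has non-zero differential \cite[Theorem 2]{Le}.
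\item[(T2)] Let a simple critical point $c$ of $f$ be preperiodic to a repelling cycle, with no other critical point in its orbit. Let $y_g$ be the continuation of $f^k(c)$, $k\ge1$, as a preperiodic point. Then $g\mapsto g^k(c_g)-y_g$ has non-zero differential at $f$ \cite{LSS}.
\end{itemize}

A \emph{disk} in $\poly(3)$ means a topologically embedded open disk. If a disk lies in an algebraic curve, then it remains connected after the singular points are removed. So it lies in one irreducible component, and is open there away from the singular points.

\begin{lem}\label{lem-alg}
Let $W\neq Y$ be hyperbolic components in $\cC(3)$. Then $\ol W\cap\ol Y$ is contained in an algebraic curve. Each of its elements has a parabolic cycle or a preperiodic critical point in the Julia set.
\end{lem}

\begin{proof}
By (d), two rational rays land together on one of the components and not on the other. Let $f\in\ol W\cap\ol Y$. If both landing points for $f$ were eventually repelling and not precritical, the landing pattern would be constant near $f$ \cite[Lemma B.1]{GM}. So the orbit of one of them contains a parabolic or a critical point. Its period and preperiod are bounded in terms of the two angles, so $f$ satisfies one of finitely many non-trivial polynomial equations.
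\end{proof}

\subsection{Components of disjoint type}

A hyperbolic component $W\subset\cC(3)$ is of \emph{disjoint type} if its elements have two attracting cycles. Let $n_1,n_2$ be their periods. The two multipliers give a biholomorphism $W\to\D^2$ \cite{Mi}, whose inverse we denote by $w$. Put $\D_*=\ol\D\setminus\{1\}$ and $S_*=\partial\D\setminus\{1\}$. Let $Z_W$ be the algebraic curve of those $f$ for which $f^{n_1}$ or $f^{n_2}$ has a fixed point with derivative $1$.

\begin{lem}\label{lem-w}
The map $w$ extends biholomorphically to a neighborhood of each point of $\D_*^2$, and is injective on $\D_*^2$. We have $\ol W\setminus Z_W\subset w(\D_*^2)$, and $w^{-1}$ is continuous on $\ol W\setminus Z_W$.
\end{lem}

\begin{proof}
The cluster set of $w$ at $t=(t_1,t_2)\in\D_*^2$ is connected. Since $t_i\ne1$, its elements have two distinct cycles of exact periods $n_i$ and multipliers $t_i$. Such maps are isolated by (T1). So the cluster set is a point, and $w$ extends as the local inverse of the multiplier map.

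By (FS), $w(t)$ has no other non-repelling cycle. If $w(t)=w(t')$, then $w$ therefore sends points of $\D^2$ near $t$ and near $t'$ to the same maps, so $t=t'$. Finally, if $t^k\to t\notin\D_*^2$, then all limits of $w(t^k)$ lie in $Z_W$. This gives the last two assertions.
\end{proof}

We recall the local picture of a satellite bifurcation. Let $f$ have a cycle of period $n$ whose multiplier $\zeta\neq1$ is a root of unity of order $q$, with one cycle of petals. For nearby maps, the only cycles of bounded period near it are its continuation, with multiplier $t$, and one cycle of period $qn$, with multiplier $1-q^2(t/\zeta-1)+O((t-\zeta)^2)$.

Suppose $t=r\zeta$ with $r$ real. In a suitable coordinate $Z=\mathrm{const}/z^q$, the $qn$-th iterate is a small perturbation of $Z\mapsto r^{-q^2}Z+1$. So the $q$ petals $\{\re Z>R\}$ stay invariant. They are attracted to the continuation if $r<1$, and to $q$ different points of the new cycle if $r>1$.

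\begin{defn}[Faces and satellites]
A \emph{face} of $W$ is a disk $w(\{\zeta\}\times\D)$ or $w(\D\times\{\zeta\})$, where $\zeta\ne1$ is a root of unity. The faces thus form two \emph{families}.

By (FS), the first cycle of $w(\zeta,t_2)$ has one cycle of petals for every $t_2\in\D_*$. By (T1), the multiplier of the new cycle and $t_2$ are local coordinates there. Hence a component $W^\zeta$ of disjoint type, the \emph{satellite}, is attached along $w(\{\zeta\}\times\D)$. Its parametrization $w^\zeta$ extends holomorphically to $(1,t_2)$, and $w^\zeta(1,t_2)=w(\zeta,t_2)$. The same applies to the other family.
\end{defn}

By Lemma~\ref{lem-local}, the satellites of a component of $X$ are components of $X$. The only components of disjoint type whose closures meet $w(\{\zeta\}\times\D)$ are $W$ and $W^\zeta$. Indeed, the second attracting cycle persists, and any other attracting cycle of bounded period must be near the parabolic one.

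\begin{lem}\label{lem-face}
Let $W$ be of disjoint type, let $Y\ne W$ be a hyperbolic component, and let $\Pi\subset\ol W\cap\ol Y$ be a disk not contained in $Z_W$. Then, apart from finitely many points, $\Pi$ is an open subset of a face of $W$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem-alg}, $\Pi$ lies in an irreducible curve, which meets $Z_W$ in a finite set. Remove this set and the singular points. On the remaining connected Riemann surface, $(t_1,t_2)=w^{-1}$ is holomorphic and injective, and $\max|t_i|=1$. So one coordinate is a constant $\zeta\in S_*$ and the other takes values in $\D$. If $\zeta$ were not a root of unity, these maps would have no parabolic cycle and no preperiodic critical point in the Julia set, contradicting Lemma~\ref{lem-alg}.
\end{proof}

\subsection{Counting components}

For $W$ of disjoint type, let $\nu_i(W)$ be the largest number of components of the immediate basin of the $i$-th cycle whose closures have a common point. Clearly $\nu_i\le n_i$.

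Each of these basin components has exactly one boundary point fixed by the return map, and a common boundary point of two of them is such a point. The local picture above therefore gives
\begin{equation}\label{eq-nu}
 \nu_1(W^\zeta)=\text{the order of }\zeta .
\end{equation}

For $f\in X^h$, define
\[
 \mu(f)=\limsup_{g\to f}\ \#\{\text{components $Y$ of $X$, not of disjoint type, with }g\in\ol Y\}.
\]

\begin{lem}\label{lem-count}
Let $W$ be a component of $X$ of disjoint type, and let $\xi$ be a root of unity with $\xi^{n_1}\ne1$. Then $\mu=\nu_1(W)$ on $w(\D\times\{\xi\})$.
\end{lem}

\begin{proof}
Let $f$ lie in this face. Let $B_1,\dots,B_{n_1}$ be the components of the immediate basin of its attracting cycle. They are Jordan domains, since $f$ is geometrically finite. One critical point $c_1$ lies in their union, and the other one, $c_2$, lies in the parabolic basin.

The set $L=\bigcup\partial B_i$ contains no parabolic point. Indeed, $f^{n_1n_2}$ would fix such a point and a domain $B_i$ approaching it between two consecutive petals, whereas it rotates the petals by $\xi^{n_1}\neq1$. So $L$ is disjoint from the closure of the critical orbits and is a hyperbolic set. It undergoes a holomorphic motion $h_g$ for $g$ near $f$, which we extend to the plane. The domains $B_i(g)=h_g(B_i)$ form the immediate basin for $g$, and do not contain $c_2$. They touch each other as they do for maps in $W$.

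\emph{Claim.} Let $g_0$ be near $f$, and suppose that $y_0=g_0^k(c_2)$ lies in $\partial B_i(g_0)$ and is preperiodic. Then all $g$ near $g_0$ with $g^k(c_2)\in B_i(g)$ belong to a single hyperbolic component $Y_i$, and $g_0\in\ol Y_i$. Different indices $i$ give different components.

To see this, base the motion at $g_0$. By (T2), there are local coordinates $g=(u,v)$ with $v=g^k(c_2)-h_g(y_0)$. For $y$ near $y_0$ and each $u$, Rouch\'e's theorem shows that the equation $g^k(c_2)=h_g(y)$ has a unique small solution $v(u,y)$. It is continuous in $(u,y)$, and all $g$ near $g_0$ arise in this way. Since $B_i(g_0)$ is a Jordan domain, its points near $y_0$ can be joined inside it by short arcs. This gives $Y_i$. On $Y_i$, the point $c_1$ is the only critical point in the immediate basin. The number of iterates needed to go from the basin component of $c_1$ to that of $g^k(c_2)$ is thus an invariant of $Y_i$, and it determines $i$. The claim follows.

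Now let $g_0$ near $f$ lie in the closures of at least two components $Y$ not of disjoint type. On each of them, a fixed iterate of $c_2$ lies in the immediate basin. As $g_0$ is not hyperbolic, $g_0^k(c_2)\in h_{g_0}(L)$ for large $k$. So $g_0$ has no parabolic cycle, and $c_2$ is preperiodic by Lemma~\ref{lem-alg}. By the claim, every such $Y$ is one of the $Y_i$. This proves $\mu(f)\le\nu_1(W)$.

For the other inequality, take a repelling periodic point $x\in K(F)\cap L$ at which $\nu_1(W)$ of the $B_i$ meet. These $B_i$ lie in $K(F)$ by Lemma~\ref{lem-local}. There are $g_0$ arbitrarily near $f$ for which an iterate of $F_{g_0}$ sends $c_2$ to $x$. Otherwise the iterated preimages of $x$, and hence the Julia set of $F_g$, would move holomorphically near $f$. That is impossible, since the parabolic cycle of $f$ can be made attracting. For such a $g_0$, the claim gives $\nu_1(W)$ components $Y_i$, and they lie in $X$ by Lemma~\ref{lem-local}.
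\end{proof}

\section{Homeomorphisms and multipliers}

From now on $H:X^h\to\wt X^h$ is a homeomorphism, and objects attached to $\wt X$ carry a tilde. Our goal in this section is the following theorem.

\begin{thm}\label{thm-mult}
Let $W$ be a component of $X$ of disjoint type. Then $\wt W=H(W)$ is of disjoint type. If its cycles are suitably numbered, there are $\varepsilon_1,\varepsilon_2\in\{\pm1\}$ such that
\begin{equation}\label{eq-mult}
 H(w(t_1,t_2))=\wt w(t_1^{\varepsilon_1},t_2^{\varepsilon_2})\qquad\text{for }(t_1,t_2)\in S_*^2 .
\end{equation}
Moreover, $H(W^\zeta)=\wt W^{\zeta^{\varepsilon_1}}$ for all roots of unity $\zeta$ of sufficiently large order.
\end{thm}

\begin{lem}\label{lem-type}
$\wt W$ is of disjoint type.
\end{lem}

\begin{proof}
Suppose that the maps in $\wt W$ have a single attracting cycle, of period $n$. Let $\Per_n(\zeta)$ be the curve of maps $g$ for which $g^n$ has a fixed point with derivative $\zeta$. Its degree is bounded independently of $\zeta$. We shall show that $H$ sends too many faces of $W$ into such a curve.

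Suppose that both critical points of $g$ lie in the basin of a parabolic cycle of period $n$, whose multiplier has order $q$, with one cycle of petals. The \emph{phase} of $g$ is the class $\pm e\in\Z/qn\Z$ such that $c_2$ and $g^e(c_1)$ converge through the same petal. The sign accounts for the numbering of the critical points.

\emph{Step 1.} The center of $\wt W$ satisfies a relation $g^a(c_1)=g^b(c_2)$, with both sides on the attracting cycle. Fix $k$. For $1\le j\le k$, take an irreducible component through the center of the curve
\[
 g^{a+jn}(c_1)=g^b(c_2).
\]
Mark the critical points and a point of the cycle, and normalize. The multiplier $\rho$ is not constant on the resulting Riemann surface. Otherwise it would vanish identically, and $\wt W$ would contain a curve of postcritically finite maps.

On the component of $\{|\rho|<1\}$ containing the center, both critical points are attracted to the cycle. So this component lies over $\wt W$, and $\rho$ maps it properly onto $\D$. Choose an arc $I\subset S_*$ containing no critical value of $\rho$, for any $j$. We get arcs $\gamma_j:I\to\partial\wt W$ with $\rho(\gamma_j(\zeta))=\zeta$.

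Let $\zeta\in I$ have order $q>k$. Then $\gamma_j(\zeta)$ is parabolic and has a single grand orbit of critical points. So it has one cycle of petals, and its phase is $\pm(a-b+jn)$. At least $k/2$ different phases occur as $j$ varies.

By (T1), a small neighborhood $\Pi_j(\zeta)$ of $\gamma_j(\zeta)$ in $\Per_n(\zeta)$ is a disk. Perturb its elements to have multiplier $r\zeta$. For $r<1$ we obtain a connected set of hyperbolic maps which meets $\wt W$. For $r>1$ we obtain maps in another component, which belongs to $\wt X$ by Lemma~\ref{lem-local}. So $\Pi_j(\zeta)$ lies in the closures of $\wt W$ and of a second component of $\wt X$.

\emph{Step 2.} Call such a $\zeta$ \emph{bad for $j$} if $H^{-1}(\Pi_j(\zeta))\subset Z_W$ for some choice of $\Pi_j(\zeta)$. The bad points are nowhere dense in $I$. Indeed, if they were dense in a subarc $I_0$, then $H^{-1}(\gamma_j(I_0))\subset Z_W$. Choose a bad $\zeta$ in the interior of $I_0$ such that $H^{-1}(\gamma_j(\zeta))$ is a smooth point of $Z_W$. Then $H^{-1}(\Pi_j(\zeta))$ is a neighborhood of this point in $Z_W$, so $\gamma_j(\zeta')\in\Pi_j(\zeta)$ for $\zeta'$ near $\zeta$. This is absurd, because the only non-repelling multiplier of a map in $\Pi_j(\zeta)$ is $\zeta$.

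Hence infinitely many $\zeta\in I$ are bad for no $j\le k$. Fix one. By Lemma~\ref{lem-face}, there are faces $\Delta_j$ of $W$ such that $H(\Delta_j)$ contains an open subset of $\Pi_j(\zeta)$. As $\Delta_j$ lies in the closure of a satellite, Lemma~\ref{lem-alg} places $H(\Delta_j)$ in an irreducible curve. Therefore $H(\Delta_j)\subset\Per_n(\zeta)$.

\emph{Step 3.} The critical orbits are uniformly bounded on $H(\Delta_j)$, and converge to the parabolic cycle on an open subset. By Vitali's theorem they converge to it on all of $H(\Delta_j)$, apart from finitely many points. Outside a countable set, no critical point lands on this cycle and there is one cycle of petals. There the phase is locally constant, hence constant. So at least $k/2$ of the faces $\Delta_j$ are different, and at least $k/4$ of these belong to one family.

By Lemma~\ref{lem-alg}, $H$ sends the closures of $w(\D\times\{-1\})$ and $w(\{-1\}\times\D)$ into an algebraic curve $Z$, which is independent of $k$ and $\zeta$. The closures of our $k/4$ faces meet one of these two sets at distinct points. Thus
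\[
 \#(Z\cap\Per_n(\zeta))\ge k/4
\]
for infinitely many $\zeta$. Only finitely many of the curves $\Per_n(\zeta)$ share a component with $Z$. For large $k$ this contradicts B\'ezout's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-mult}]
\emph{Step 1: faces.} Call a face $\Delta$ of $W$ \emph{regular} if $\Delta\not\subset Z_W$ and $H(\Delta)\not\subset Z_{\wt W}$. Lemma~\ref{lem-face}, applied to $H(\Delta)$ and then to the preimage of the face obtained, shows that $H$ maps the closure of a regular face onto the closure of a face of $\wt W$. It maps the attached satellite onto the attached satellite, by Lemma~\ref{lem-type}.

In each family, the parameters $\zeta$ of non-regular faces can accumulate only at $1$. Otherwise a fixed algebraic curve would contain infinitely many disjoint disks, with parametrizations converging locally uniformly to that of a disk. This contradicts invariance of domain.

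\emph{Step 2: orders.} By Lemma~\ref{lem-type} for $H$ and $H^{-1}$, we have $\mu\circ H=\mu$. Each family has infinitely many regular faces, so Lemma~\ref{lem-count} applies simultaneously to one of them and to its image. Hence $\max(\nu_1,\nu_2)$ takes the same value on $W$ and on $H(W)$.

This holds for every component of disjoint type, in particular for satellites. By \eqref{eq-nu}, the roots of unity defining a regular face and its image have the same order, as soon as one of the two orders exceeds all the periods $n_i,\wt n_i$.

\emph{Step 3: the local form.} Let
\[
 \Omega=\{t\in\D_*^2;\ w(t)\notin Z_W,\ H(w(t))\notin Z_{\wt W}\}.
\]
On this relatively open set, $h=\wt w^{-1}\circ H\circ w$ is a homeomorphism onto the analogous set for $H^{-1}$. If $\{\zeta\}\times\D_*$ meets $\Omega$, with $\zeta$ a root of unity, then the corresponding face is regular. Conversely, for a regular face, $\Omega$ contains all but finitely many points of $\{\zeta\}\times\D_*$. The same holds in the other family. So $\Omega\cap S_*^2$ is dense in $S_*^2$.

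Take a product of arcs $I_1\times I_2\subset\Omega\cap S_*^2$. For roots of unity $\zeta\in I_1$ and $\xi\in I_2$, the two faces with $w(\zeta,\xi)$ in their closures must have images in different families. So, after renumbering the cycles of $\wt W$, continuity gives
\[
 h(t_1,t_2)=(R_1(t_1),R_2(t_2))\quad\text{on }I_1\times I_2,
\]
where each $R_i$ is a homeomorphism between arcs.

Both $R_i$ and $R_i^{-1}$ send roots of unity to roots of unity, and they preserve large orders. Count the roots of large prime order in a subarc and in its image. By equidistribution $R_i$ preserves length, so $R_i(t)=\eta t^{\pm1}$ for a root of unity $\eta$. Preservation of large prime orders forces $\eta=1$.

\emph{Step 4: the global form.} Consider $S_*\times\{\xi\}$, where $\xi\ne-1$ defines a regular face. The image of that face determines the numbering and the sign $\varepsilon_2$ at all points of $S_*\times\{\xi\}$ in $\Omega$. The sign $\varepsilon_1$ cannot change at one of the finitely many remaining points. By continuity this could only happen at $t_1=-1$, and $H$ would then fail to be injective. The same holds for the other family. Any two boxes $I_1\times I_2$ are joined by such circles. So the numbering and the signs are the same everywhere, and \eqref{eq-mult} follows by density.

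Finally, let the order of $\zeta$ exceed the four periods. Then $\Delta=w(\{\zeta\}\times\D)$ is disjoint from $Z_W$. By \eqref{eq-mult}, the irreducible curve containing $H(\Delta)$ also contains $\wt w(\{\zeta^{\varepsilon_1}\}\times\D)$, which is disjoint from $Z_{\wt W}$. So $\Delta$ is regular, and Step 1 gives the last assertion.
\end{proof}

\section{Parabolic implosion}\label{sec-impl}

This section describes the components of disjoint type near a parabolic polynomial. For the general theory see \cite{Do,Sh2,BE}. Writing $\iota$ for the holomorphic index, we use the following inequality of Buff and Epstein \cite{BE}.
\begin{itemize}
\item[(BE)] If a fixed point of a rational map has multiplier $1$ and $q$ petals, and its immediate basin contains only $q$ grand orbit classes of critical points, then $\re\bigl(\frac{q+1}2-\iota\bigr)>q/\pi^2$.
\end{itemize}

\subsection{Coordinates and horn maps}

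Let $f_*\in\poly(3)$ have a cycle of period $N$ with multiplier $1$ and one petal. For $f$ near $f_*$, the map $F=f^N$ has two fixed points near a given point of this cycle. Write their multipliers as $e^{2\pi i\alpha_1},e^{2\pi i\alpha_2}$ with $\alpha_j$ small. The function
\[
 \kappa(f)=1/\alpha_1+1/\alpha_2
\]
is holomorphic near $f_*$. On the parabolic curve, where the two points coincide, it equals $2\pi i(1-\iota)$.

Assume that $\kappa_*=\kappa(f_*)$ is \emph{real}. By (BE), both critical points of $f_*$ lie in the immediate basin of the cycle, and have different grand orbits. By (T1) the parabolic curve is smooth. Assume also that $\kappa$ is a local parameter on it, and write its elements as $f_\kappa$.

By (T1) again, there is a holomorphic family $f(s,\kappa)$, for $s$ near $\infty$ and $\kappa$ near $\kappa_*$, characterized by
\[
 1/\alpha_1=s,\qquad 1/\alpha_2=\kappa-s,\qquad f(\infty,\kappa)=f_\kappa .
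\]
We always take $\re s>0$. The first fixed point is attracting when $\im s<0$, and the second one when $\im(\kappa-s)<0$. The maps for which both are attracting lie in a component $W_0$ of disjoint type. For real $s$ and $\kappa$,
\begin{equation}\label{eq-W0}
 f(s,\kappa)=w_0(e^{2\pi i/s},e^{2\pi i/(\kappa-s)}).
\end{equation}

For $f_\kappa$, let $B$ be the immediate basin of the parabolic fixed point of $F$. Let $\Phi:B\to\C$ be the attracting Fatou coordinate, and let $\Psi:\C\to\C$ be the inverse of the repelling one. They can be chosen holomorphic in $\kappa$ and so that the \emph{horn map} $E=\Phi\circ\Psi$, defined on $\Psi^{-1}(B)$, satisfies
\[
 E(z)=z+\mathsf e(z),\qquad \mathsf e(z)=\sum_{k\ge1}\mathsf e_k(\kappa)e^{2\pi ikz}
\]
on an upper half-plane. We use the following standard facts.
\begin{itemize}
\item[(I1)] $\Phi$, and $E$ on each component of its domain, are branched coverings of $\C$ of infinite degree. In particular $\mathsf e\not\equiv0$. The map $\Psi$ is a covering over the complement of the closure of the postcritical set.
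\item[(I2)] For $f(n+\sigma,\kappa)$, the iterates $F^n$ converge to $\Psi(\Phi-\sigma)$ on $B$ as $n\to\infty$, locally uniformly in all variables.
\item[(I3)] For $f(n+\sigma,\kappa)$, there is a return map around the first fixed point, defined for $e^{2\pi iz}$ in a fixed neighborhood of $0$. It converges to the map induced by $E-\sigma$. For small $\sigma$, its fixed points near $0$, other than $0$, correspond injectively to cycles of $F$ of period $n$ with the same multipliers.
\end{itemize}

\begin{lem}\label{lem-Lambda}
The function $\mathsf e_1$ is not identically zero. Suppose $\mathsf e_1(\kappa_*)\ne0$, and let $\Lambda(\sigma,\kappa)$ be the multiplier of the fixed point of $E-\sigma$ which tends to $+i\infty$ as $\sigma\to0$. Then $\Lambda$ is holomorphic near $(0,\kappa_*)$, and
\[
 \frac1{\log\Lambda}=\frac1{2\pi i\sigma}+R(\kappa)+O(\sigma),\qquad\re R(\kappa_*)>0 .
\]
\end{lem}

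\begin{proof}
Let $\im\kappa<0$, and let $\mathsf e_k(\kappa)$ be the first non-zero coefficient. For small $\sigma$ on the positive imaginary axis, the map induced by $E-\sigma$ has $k$ attracting fixed points near $0$. By (I3), $f(n+\sigma,\kappa)$ has $k$ attracting cycles besides the second fixed point. So $k=1$.

Now assume $\mathsf e_1(\kappa_*)\neq0$. By (I3), $\Lambda$ is the limit of the multiplier $\Lambda_n(\sigma,\kappa)$ of the cycle which bifurcates from the first fixed point at $s=n$. The expansion exists because $\Lambda=1+2\pi i\sigma+O(\sigma^2)$.

Let $\iota_n$ be the index of $F^n$ at the first fixed point of $f(n,\kappa)$. The sum of $1/\log(\text{multiplier})$ over the $n+1$ nearby fixed points of $F^n$ is
\[
 -\frac{n+\sigma}{2\pi i\sigma}+\frac n{\log\Lambda_n},
\]
and it tends to $\frac{n+1}2-\iota_n$ as $\sigma\to0$. If $\im\kappa<0$, one critical point is attracted to the second fixed point, so (BE) applies to $F^n$ with $q=n$. Dividing by $n$ and letting $n\to\infty$, we get $\re R(\kappa)\ge1/\pi^2$. This extends to $\kappa_*$ by continuity.
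\end{proof}

\begin{defn}
We call $f_*$ \emph{admissible of period $N$} if it satisfies the assumptions above and $\mathsf e_1(\kappa_*)\ne0$.
\end{defn}

\subsection{The first satellites}

Let $f_*$ be admissible. Define $m(\rho,\kappa)$ near $(1,\kappa_*)$ by $\Lambda(m,\kappa)=\rho$. For real $t$ near $0$ and real $\tau$ near $\kappa_*$, define $p=p(t,\tau)$ by
\begin{equation}\label{eq-p}
 p-\tau=m(e^{it},p).
\end{equation}
Define $m_n$ and $p_n$ likewise from $\Lambda_n$, so that $p_n\to p$. Let $W_n$ be the satellite of $W_0$ at $t_1=e^{2\pi i/n}$. By analytic continuation from $t=0$,
\begin{equation}\label{eq-Wn}
 w_n(e^{it},e^{2\pi i/(\tau-n)})=f(n+p_n(t,\tau)-\tau,\ p_n(t,\tau)).
\end{equation}

Lemma~\ref{lem-Lambda} gives
\begin{equation}\label{eq-fold}
 p(t,\tau)=\tau+\frac t{2\pi}+O(t^2),\qquad\im p(t,\tau)=\frac{\re R(\tau)}{2\pi}\,t^2+O(t^3).
\end{equation}
So $p$ is a real-analytic local diffeomorphism for small $t>0$, and its image covers a half-disk
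\[
 \Sigma=\{\kappa;\ |\kappa-\kappa_*|<\delta,\ \im\kappa>0\}.
\]

\subsection{Small components}

Suppose in addition that $f_*$ lies in a copy $X$ of period $N$, and that the parabolic point is a fixed point of its cubic-like restriction. By Lemma~\ref{lem-local}, both critical points $c_1,c_2$ lie in $B$. So $K(F)=\ol B$ is a closed Jordan disk, which moves holomorphically with $\kappa$. The last part of the next proof is McMullen's rescaling argument \cite{Mc}.

\begin{lem}\label{lem-small}
Let $\kappa_0=p(t_0,\tau)\in\Sigma$, and let $\Delta$ be a small round disk centered at $\kappa_0$. There are holomorphic functions $k_n:\{|\rho|<2\}\to\Delta$, converging locally uniformly to a non-constant function $k$, with the following property. For large $n$ there is a component of $X$ of disjoint type whose parametrization sends $(\rho,e^{2\pi i/(\tau-n)})$ to
\[
 f(n+k_n(\rho)-\tau,\ k_n(\rho))\qquad\text{for all }\rho\in\D_*.
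\]
\end{lem}

\begin{proof}
For $\kappa\in\Delta$ put $\sigma=\kappa-\tau$. Fix a left half-plane which $\Psi$ maps univalently into $U'$. Let $\cD_\kappa$ be the set of $z$ such that $\Psi(z-l)\in B$ for all large integers $l$. It is a union of components of $\Psi^{-1}(B)$, and contains an upper half-plane. If $\Delta$ is small, all the sets $\cD_\kappa$ omit a common disk. The critical values of $E-\sigma$ on $\cD_\kappa$ are the numbers $\Phi(c_i)+l-\sigma$ with $l\in\Z$. For such a critical value $z_0$, put $z_{j+1}=E(z_j)-\sigma$ as long as $z_j\in\cD_\kappa$.

\emph{Step 1: an orbit reaching the Julia set.} The map $E-\sigma$ has a fixed point $z_*(\kappa)$ whose multiplier $\Lambda(\kappa-\tau,\kappa)$ is non-constant and has modulus one at $\kappa_0$. Take a parameter where $z_*$ is attracting, with non-zero multiplier. By (I1) and Fatou's argument, $z_*$ attracts an infinite orbit $(z_j)$ of a critical value.

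This orbit cannot stay in $\cD_\kappa$ for all $\kappa\in\Delta$. If it did, the functions $z_j$ would form a normal family, and so would converge to $z_*$ throughout $\Delta$. Where $z_*$ is repelling, this forces $z_j=z_*$ for large $j$. By Baire's theorem $z_j\equiv z_*$ for some $j$, a contradiction.

So there are a critical value and an integer $j$ such that $z_0,\dots,z_{j-1}\in\cD_\kappa$ for all $\kappa\in\Delta$, while $z_j\in\cD_\kappa$ for some but not all $\kappa$. Choose them with $j$ minimal. Then no $z_i$ with $i<j$ is a critical point of $E$ for all $\kappa$, since $z_{i+1}$ would be a critical value with a smaller $j$. So these $z_i$ are non-critical outside a discrete set of parameters.

Take a boundary point of $\{\kappa;\ z_j\in\cD_\kappa\}$ in $\Delta$, and a large integer $l'$. At this point $y=\Psi(z_j-l')$ lies in $\partial B$, and at some nearby points it lies in $B$. Repelling periodic points are dense in $\partial B$. By Hurwitz's theorem, there is a parameter $\kappa_1$, outside the discrete set, at which $y$ equals a repelling periodic point $x\in\partial B$, with $y\not\equiv x$.

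Write $z_0=\Phi(c)+l-\sigma$ with $c\in\{c_1,c_2\}$. The map
\[
 G(z)=\Psi\bigl((E-\sigma)^j(\Phi(z)+l-\sigma)-l'\bigr)
\]
is holomorphic near $(\kappa,z)=(\kappa_1,c)$. It has a simple critical point at $c$, and $G(c)=y$.

\emph{Step 2: rescaling.} Let $x$ have period $r$ and multiplier $\eta$ under $F$, and let $\ell$ be a linearizing coordinate at $x$. Write
\[
 \ell(G(c+u))=A+Cu^2+O(u^3).
\]
Here $A(\kappa_1)=0$, $A\not\equiv0$ and $C(\kappa_1)\ne0$. The preimages of $c$ in $B$ accumulate at $x$, and $c$ is not postcritical. So for some $h$ and some non-vanishing functions $\beta,D$ of $\kappa$,
\[
 F^h(\ell^{-1}(\beta+v))=c+Dv+O(v^2).
\]

Put $Z=CD\eta^iu$ and $\vartheta=CD^2\eta^i(\eta^iA-\beta)$. For large $i$, the function $\vartheta$ has a zero near $\kappa_1$. It is a coordinate on a small disk about this zero; these disks shrink to $\kappa_1$, and their images exhaust $\C$. In these variables $F^{h+ir}\circ G$ converges to $Z\mapsto Z^2+\vartheta$ as $i\to\infty$.

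The equations $Z^2+\vartheta=Z$, $2Z=\rho$ have a non-degenerate solution $(\vartheta,Z)$ for every $\rho$. So for a fixed large $i$, the map $F^{h+ir}\circ G$ has a fixed point of multiplier $\rho$ at a parameter $\kappa=k(\rho)$, holomorphic and non-constant on $|\rho|<3$.

\emph{Step 3: perturbation.} By (I2), $F^{h+ir}\circ G$ is a limit of iterates of $F$ for $f(n+\kappa-\tau,\kappa)$. The orbits involved stay in $U'$, by the definition of $\cD_\kappa$. We obtain functions $k_n\to k$ and periodic points with derivative $\rho$. At $\rho=0$ the iterate in question has local degree two, so it goes around the cycle exactly once. Hence $\rho$ is the multiplier of the cycle.

The second fixed point has multiplier $e^{2\pi i/(\tau-n)}\in S_*$. By (T1) it can be made attracting while $\rho$ stays near $0$. This gives a component of disjoint type, which lies in $X$ by Lemma~\ref{lem-local}. The stated formula holds near $\rho=0$, and hence on $\D_*$.
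\end{proof}

\section{Homeomorphisms and horn maps}

Let $N$ be the period of $X$. The next theorem converts the boundary information of Theorem~\ref{thm-mult} into an identity between analytic invariants.

\begin{thm}\label{thm-horn}
After replacing $\wt X$ by its complex conjugate if necessary, there is $f_*\in X^h$ with the following properties.
\begin{enumerate}
\item $f_*$ is admissible of period $N$, and its cubic-like restriction has a parabolic fixed point.
\item $\wt f_*=H(f_*)$ is admissible, of some period $\wt N$.
\item For suitable Fatou coordinates, $E=\wt E$ on an upper half-plane.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: choice of $f_*$.} By (b), some $f^\sharp\in X$ has a cubic-like restriction hybrid equivalent to $z+z^3$, and so with a triple fixed point. By (FS), $f^\sharp$ is isolated among the maps having such a point. Hence the coefficients of the reduced Weierstrass polynomial of $F_g(z)-z$ define a finite, and thus open, map from a neighborhood of $f^\sharp$ to $\C^2$.

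So there is a curve through $f^\sharp$ along which the triple point splits into a double point and a simple one. The sum of their indices is bounded, and the index of the simple point tends to infinity. Therefore $\kappa$ has a pole on this curve at $f^\sharp$, and takes all large real values.

By Lemma~\ref{lem-Lambda}, we find a real interval $\Gamma$ of values of $\kappa$ for which $f_\kappa$ is admissible. The component $W_0$ lies in $X$ by Lemma~\ref{lem-local}, so these $f_\kappa$ lie in $X^h$.

Apply Theorem~\ref{thm-mult} to $W_0$. After conjugating $\wt X$ if necessary, $\varepsilon_1=1$. By \eqref{eq-W0}, for real $s$ and $\kappa\in\Gamma$, the map $H(f(s,\kappa))$ has two cycles of fixed periods with multipliers
\[
 e^{2\pi i/s}\quad\text{and}\quad e^{2\pi i\varepsilon_2/(\kappa-s)}.
\]
Let $s\to\infty$. Since $H$ is injective, (FS) shows that for all but finitely many $\kappa$ both cycles converge to the same parabolic cycle of $H(f_\kappa)$, and that this cycle has one cycle of petals. Its multiplier is $1$, because both multipliers tend to $1$.

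The function $\kappa$ of Section~\ref{sec-impl} is thus defined near $H(f_\kappa)$. It takes the value $s+\varepsilon_2(\kappa-s)$ at $H(f(s,\kappa))$. This must stay bounded, so $\varepsilon_2=1$ and $\kappa(H(f_\kappa))=\kappa$.

In particular $\kappa$ is not constant on the parabolic curve through $H(f_\kappa)$. Avoiding a discrete set, we can choose $\kappa_*\in\Gamma$ so that both $f_*=f_{\kappa_*}$ and $\wt f_*=H(f_*)$ are admissible. Then $H(f(s,\kappa))=\wt f(s,\kappa)$ for real $s,\kappa$, and $H(W_0)=\wt W_0$.

\emph{Step 2: $H$ is real-analytic on $\Sigma$.} By Theorem~\ref{thm-mult}, $H(W_n)=\wt W_n$ for large $n$. Consider \eqref{eq-mult} for $W_n$, and let $t_1\to1$. The limit is $H(w_0(e^{2\pi i/n},t_2))=\wt w_0(e^{2\pi i/n},t_2)$. So the two cycles are not interchanged, and the second sign is $+1$. Along a subsequence the first sign is a constant $\varepsilon$.

Letting $n\to\infty$ in \eqref{eq-Wn}, we get
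\begin{equation}\label{eq-psi}
 H(f_{p(t,\tau)})=\wt f_{\wt p(\varepsilon t,\tau)} .
\end{equation}
Thus $H(f_\kappa)=\wt f_{\psi(\kappa)}$ for $\kappa\in\ol\Sigma$, where $\psi$ is continuous on $\ol\Sigma$ and real-analytic on $\Sigma$. It is the identity on the real segment of $\partial\Sigma$, and $\im\psi>0$ on $\Sigma$ by \eqref{eq-fold}.

\emph{Step 3: $\psi$ is the identity.} Fix $\kappa_0=p(t_0,\tau)\in\Sigma$, and apply Lemma~\ref{lem-small} to a small disk $\Delta\Subset\Sigma$ around it. Put $g_n(\rho)=f(n+k_n(\rho)-\tau,k_n(\rho))$.

By Theorem~\ref{thm-mult}, the restriction of $H\circ g_n$ to the unit circle is the boundary value of a bounded holomorphic or antiholomorphic map $\D\to\poly(3)$. The boundary values lie in a small ball around $\wt f_*$, so the whole image does, and we may compose with $\kappa$. Let $n\to\infty$ along a subsequence. We find that $\psi\circ k$ extends from the unit circle to $\D$ holomorphically or antiholomorphically.

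Hence $\oint(\psi\circ k)\,dk=0$ or $\oint(\psi\circ k)\,d\bar k=0$. By Stokes' formula,
\[
 \iint_\D\psi_{\bar\kappa}(k(\rho))\,|k'(\rho)|^2\,dA=0
 \quad\text{or}\quad
 \iint_\D\psi_{\kappa}(k(\rho))\,|k'(\rho)|^2\,dA=0 .
\]
The function $k$ is non-constant, and its image lies in $\ol\Delta$. Shrinking $\Delta$, we get $\psi_\kappa(\kappa_0)\psi_{\bar\kappa}(\kappa_0)=0$.

This holds at every $\kappa_0\in\Sigma$. By real-analyticity, $\psi$ is holomorphic or antiholomorphic on $\Sigma$. Its boundary values then give $\psi(\kappa)=\kappa$ or $\psi(\kappa)=\bar\kappa$, and the second case is excluded by $\im\psi>0$.

\emph{Step 4: the horn maps.} Now \eqref{eq-psi} reads $p(t,\tau)=\wt p(\varepsilon t,\tau)$, so $\varepsilon=1$ by \eqref{eq-fold}. By \eqref{eq-p}, $m=\wt m$ on the surface $\{(e^{it},p(t,\tau))\}$. This surface is totally real in $\C^2$. Hence $m\equiv\wt m$ and $\Lambda\equiv\wt\Lambda$.

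A point $z$ is fixed by $E-\sigma$ exactly when $\mathsf e(z)=\sigma$, and its multiplier is $1+\mathsf e'(z)$. So at $\kappa_*$, the functions $\mathsf e$ and $\wt{\mathsf e}$ both solve the autonomous equation
\[
 y'=\Lambda(y,\kappa_*)-1
\]
on an upper half-plane. Both take all small non-zero values, so they differ by a translation of $z$. Translating the two Fatou coordinates of $\wt f_*$ by the same constant, we obtain $E=\wt E$.
\end{proof}

\section{Horn maps and conjugacy}\label{sec-conj}

We now return from the horn map to the polynomial.

\begin{thm}\label{thm-conj}
Let $f=f_*$ and $\wt f=\wt f_*$ satisfy (1)--(3) of Theorem~\ref{thm-horn}. Then $\wt f(z)=f(z)$ or $\wt f(z)=-f(-z)$.
\end{thm}

Put $F=f^N$ and $\wt F=\wt f^{\wt N}$. Recall that each of $f,\wt f$ has two critical points, with infinite orbits and different grand orbits, both in the parabolic basin. The domains $B,\wt B$ are Jordan domains, and $F:B\to B$ has degree three.

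\begin{lem}\label{lem-basin}
$F$ and $\wt F$ are conformally conjugate on neighborhoods of the closures of $B$ and $\wt B$.
\end{lem}

\begin{proof}
Let $\cD^+$ be the component of $\Psi^{-1}(B)$ containing an upper half-plane, and let $P$ be the postcritical set of $F$ in $B$.

\emph{Step 1: a semiconjugacy.} For a large integer $k$, define $\varphi=\wt\Phi^{-1}\circ(\Phi+k)$ on an attracting petal. Since $E=\wt E$, we have
\begin{equation}\label{eq-semi}
 \varphi(\Psi(z))=\wt\Psi(z+k)
\end{equation}
on an open subset of $\cD^+$.

By (I1), $\varphi$ can be continued over $B$, with values in $\wt B$. Its only possible singularities are algebraic branch points, at points where $\Phi+k$ is a critical value of $\wt\Phi$. These critical values lie in a left half-plane, whereas $\re\Phi$ is bounded below on $P$. So for large $k$ there is no branch point in $P$. Outside $P$ there is none either, because by \eqref{eq-semi} every branch is of the form $\wt\Psi(\Psi^{-1}+k)$.

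As $B$ is simply connected, we obtain a holomorphic map $\varphi:B\to\wt B$ with $\varphi\circ F=\wt F\circ\varphi$. In the same way we obtain $\wt\varphi:\wt B\to B$, and $\wt\varphi\circ\varphi=F^{2k}$. In particular $\varphi$ is proper.

\emph{Step 2: reducing the degree.} Suppose that $\wt\varphi\circ\varphi=F^l$ and $\deg\varphi>1$. The point $c_1$ is the only critical point of $F^l|_B$ over $F^l(c_1)$, and it is simple. If $\wt\varphi$ were critical at $\varphi(c_1)$, then $c_1$ would be the only $\varphi$-preimage of that point. Its local degree under $F^l$ would then be at least $2\deg\varphi$, which is false.

So $\varphi$ is invariant under the local involution of $F$ at $c_1$. The monodromy group of $F:B\to B$ is the full symmetric group, so $\{(z,z')\in B^2;\ F(z)=F(z'),\ z\ne z'\}$ is connected. Hence $\varphi$ is constant on the fibers of $F$, and $\varphi=\varphi_1\circ F$. The map $\varphi_1$ is again a semiconjugacy, and $\wt\varphi\circ\varphi_1=F^{l-1}$.

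Repeating this, we may assume that $\varphi$ is a conformal conjugacy from $B$ to $\wt B$, which satisfies \eqref{eq-semi} on $\cD^+$ for some integer $k$.

\emph{Step 3: extension.} Take $z_0\in\partial\cD^+$ in a left half-plane where $\Psi$ is univalent. Then $\Psi(z_0)\in\partial B$ has small neighborhoods with connected intersection with $B$. By \eqref{eq-semi}, $\varphi$ extends holomorphically to one of them.

Some iterate of $F$ maps any given arc of $\partial B$ onto $\partial B$. So the functional equation extends $\varphi$ across all of $\partial B$. The extension is locally injective, because $\wt\Psi$ has no critical value in the Julia set, and $F,\wt F$ have no critical point in their Julia sets. It is injective on $\ol B$ by Carath\'eodory's theorem, and hence on a neighborhood of $\ol B$.
\end{proof}

The next lemma belongs to Ritt's theory of polynomial decomposition; compare \cite{I1}.

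\begin{lem}\label{lem-ritt}
Let $f\in\poly(3)$ have two distinct critical points, both with infinite orbits. If $\phi\circ g=f^N\circ\phi$ for non-constant polynomials $g,\phi$, then $g$ is affinely conjugate to $f^N$.
\end{lem}

\begin{proof}
Choose $\phi$ of minimal degree for the given $g$. We use Engstrom's theorem \cite{En}: if $P_1\circ Q_1=P_2\circ Q_2$, then $P_1$ and $P_2$ have a common left factor of degree $\gcd(\deg P_1,\deg P_2)$.

If $3$ divides $\deg\phi$, it gives $\phi=f\circ\phi_1$, so that $f\circ(\phi_1\circ g)=f\circ(f^N\circ\phi_1)$. Now
\[
 \frac{f(x)-f(y)}{x-y}=x^2+xy+y^2+a,\qquad a\ne0,
\]
and this conic has no polynomial parametrization. Hence $\phi_1\circ g=f^N\circ\phi_1$, contradicting minimality.

So $\deg\phi$ is prime to $\deg g=3^N$. The curve $\{f^N(x)=\phi(u)\}$ is then irreducible, and $z\mapsto(\phi(z),g(z))$ is its normalization. Let $S$ be the set of critical values of $\phi$.

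If $g(z)$ is not critical for $\phi$, then $x$ is a local parameter of the curve at $(\phi(z),g(z))$, so $z$ is not critical for $\phi$. Hence $f^N(S)\subset S$, and the points of $S$ are preperiodic.

Conversely, let $f^N(x)=\phi(u)$ with $u$ critical for $\phi$, and write $(x,u)=(\phi(z),g(z))$. The point $x$ is preperiodic, so it is not critical for $f^N$. Comparing local degrees in $f^N\circ\phi=\phi\circ g$ shows that $z$ is critical for $\phi$. So $x\in S$.

Thus $S$ is finite and completely invariant under $f^N$. Since $f$ is not conjugate to $z^3$, the set $S$ is empty and $\phi$ is affine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-conj}]
Since $K(F)=\ol B$, Lemma~\ref{lem-basin} gives analytically conjugate polynomial-like restrictions of $F$ and $\wt F$. By Inou's theorem \cite{I1}, there are then non-constant polynomials $g,\phi,\wt\phi$ with
\[
 \phi\circ g=F\circ\phi,\qquad\wt\phi\circ g=\wt F\circ\wt\phi .
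\]
By Lemma~\ref{lem-ritt}, $F$ and $\wt F$ are affinely conjugate. So $N=\wt N$, and some affine conjugate $\hat f$ of $\wt f$ has the same Julia set as $f$.

By Beardon's theorems \cite{Be}, $\hat f=A\circ f$ for a rotation $A$ preserving $J(f)$. Moreover, for $f=z^3+az+b$ with $a\neq0$, such a rotation is trivial unless $f$ is odd. If $f$ were odd, then $B$, which contains both critical points, would be invariant under $z\mapsto-z$. It would then contain the fixed point $0$, which is impossible in a parabolic basin.

So $f$ and $\wt f$ are affinely conjugate. Both are monic and centered, so the conjugacy is $z\mapsto\pm z$.
\end{proof}

\section{Rigidity}

We can now finish the argument.

\begin{proof}[Proof of the Main Theorem]
The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) are clear. Let $X=\cR(\lambda)$ and $\wt X=\cR(\wt\lambda)$, and let $H:X^h\to\wt X^h$ be a homeomorphism.

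By Theorems~\ref{thm-horn} and~\ref{thm-conj}, there are $f_*\in X$ and a symmetry $S$ with $S(f_*)\in\wt X$. The Julia set of the cubic-like restriction of $f_*$ is a Jordan curve, so $\lambda_{f_*}=\lambda$ by (c). Symmetries act on laminations through $\theta\mapsto\theta+1/2$ and $\theta\mapsto-\theta$. Therefore
\[
 S(\lambda)=\lambda_{S(f_*)}\supset\wt\lambda,
\]
and $S(X)\subset\wt X$.

The same argument for $H^{-1}$ gives a symmetry $S'$ with $S'(\wt X)\subset X$. Then $S'S(X)\subset S'(\wt X)\subset X$. Since $(S'S)^2$ is the identity, both inclusions are equalities. Hence $S(X)=\wt X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
The locus $\cC(3)$ is invariant under the symmetries, and a copy of period $N>1$ does not contain $z^3$. This gives the first statement.

If every interior component of $\cC(3)$ is hyperbolic, then the hyperbolic polynomials in a copy form its interior. By invariance of domain, every homeomorphism between two copies then satisfies (2) of the Main Theorem.
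\end{proof}

\begin{thebibliography}{LSS}

\bibitem[Be]{Be} A.~F. Beardon, \emph{Symmetries of Julia sets}, Bull. London Math. Soc. \textbf{22} (1990); \emph{Polynomials with identical Julia sets}, Complex Variables Theory Appl. \textbf{17} (1992).

\bibitem[BF]{BF} B.~Branner and N.~Fagella, \emph{Homeomorphisms between limbs of the Mandelbrot set}, J. Geom. Anal. \textbf{9} (1999).

\bibitem[BE]{BE} X.~Buff and A.~L. Epstein, \emph{A parabolic Pommerenke--Levin--Yoccoz inequality}, Fund. Math. \textbf{172} (2002), 249--289.

\bibitem[CL]{CL} A.~Ch\'eritat and D.~Le Meur, \emph{Horn maps of holomorphic functions locally pseudo-conjugate on their parabolic basins}, arXiv:2210.11211.

\bibitem[Do]{Do} A.~Douady, \emph{Does a Julia set depend continuously on the polynomial?}, Proc. Sympos. Appl. Math. \textbf{49}, Amer. Math. Soc., 1994.

\bibitem[DH]{DH} A.~Douady and J.~H. Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985).

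\bibitem[En]{En} H.~T. Engstrom, \emph{Polynomial substitutions}, Amer. J. Math. \textbf{63} (1941).

\bibitem[GM]{GM} L.~R. Goldberg and J.~Milnor, \emph{Fixed points of polynomial maps II. Fixed point portraits}, Ann. Sci. \'Ecole Norm. Sup. \textbf{26} (1993).

\bibitem[I1]{I1} H.~Inou, \emph{Extending local analytic conjugacies}, Trans. Amer. Math. Soc. \textbf{363} (2011).

\bibitem[I2]{I2} H.~Inou, \emph{Combinatorics and topology of straightening maps II: Discontinuity}, arXiv:0903.4289.

\bibitem[IK]{IK} H.~Inou and J.~Kiwi, \emph{Combinatorics and topology of straightening maps I: Compactness and bijectivity}, Adv. Math. \textbf{231} (2012).

\bibitem[IM1]{IM1} H.~Inou and S.~Mukherjee, \emph{Discontinuity of straightening in anti-holomorphic dynamics: I}, arXiv:1605.08061.

\bibitem[IM2]{IM2} H.~Inou and S.~Mukherjee, \emph{Discontinuity of straightening in anti-holomorphic dynamics: II}, arXiv:2010.01129.

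\bibitem[Ki]{Ki} J.~Kiwi, \emph{Rational laminations of complex polynomials}, Contemp. Math. \textbf{269}, Amer. Math. Soc., 2001.

\bibitem[Le]{Le} G.~Levin, \emph{Multipliers of periodic orbits in spaces of rational maps}, Ergodic Theory Dynam. Systems \textbf{31} (2011).

\bibitem[LSS]{LSS} G.~Levin, W.~Shen and S.~van Strien, \emph{Transversality for critical relations of families of rational maps: an elementary proof}, Springer Proc. Math. Stat. \textbf{285} (2019), 201--220.

\bibitem[LM]{LM} L.~Lomonaco and S.~Mukherjee, \emph{A rigidity result for some parabolic germs}, arXiv:1609.09465.

\bibitem[Mc]{Mc} C.~T. McMullen, \emph{The Mandelbrot set is universal}, in: The Mandelbrot set, theme and variations, Cambridge Univ. Press, 2000.

\bibitem[Mi]{Mi} J.~Milnor, \emph{Hyperbolic components}, with an appendix by A.~Poirier, Contemp. Math. \textbf{573}, Amer. Math. Soc., 2012.

\bibitem[SW]{SW} W.~Shen and Y.~Wang, \emph{Primitive tuning via quasiconformal surgery}, arXiv:2010.05199.

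\bibitem[Sh1]{Sh1} M.~Shishikura, \emph{On the quasiconformal surgery of rational functions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{20} (1987).

\bibitem[Sh2]{Sh2} M.~Shishikura, \emph{Bifurcation of parabolic fixed points}, in: The Mandelbrot set, theme and variations, Cambridge Univ. Press, 2000.

\end{thebibliography}

\end{document}
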